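\documentclass[10pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mydef}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Ha}{\mathcal{H}}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\title{Partial regularity in time for area-preserving flat flows in the plane including possible self-contacts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the area-preserving curvature flow of a planar set of finite perimeter, constructed by minimizing movements. The set may merge with itself, split and lose components. We prove that every such flow is a classical solution outside a bounded, relatively closed set of times of Hausdorff dimension at most $1/2$. At the remaining times its boundary consists of smooth curves with at most finitely many points of contact. Nothing is assumed about the multiplicity of the interface or the convergence of the perimeters. In particular, every planar flat flow is a distributional solution in the sense of Luckhaus and Sturzenhecker and satisfies the sharp energy inequality.
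\end{abstract}

\section{Introduction}
\subsection{Problem definition}
A family of sets $E(t)\subset\R^2$ moves by area-preserving curvature flow if
\begin{equation}\label{flow}
V=\overline\kappa-\kappa\quad\text{on }\partial E(t).
\end{equation}
Here $V$ is the velocity in the direction of the outer normal $\nu$, $\kappa$ is the curvature (positive for discs), and $\overline\kappa$ is its mean value over $\partial E(t)$. A smooth solution can run into itself in finite time \cite{MS}, so a global theory has to allow changes of topology.

The standard global solution is obtained by discretizing time. Throughout the paper, $E_0$ is a bounded open set with
\begin{equation}\label{data}
P_0:=P(E_0)<\infty,\qquad |E_0|=1,\qquad |\partial E_0|=0,
\end{equation}
where $P$ is the perimeter. The last condition is used only to attain the initial datum. Given a time step $h>0$ and the set $E_{n-1}$, let $d_{n-1}$ be the signed distance from its boundary, negative inside. In the scheme of Mugnai, Seis and Spadaro \cite{MSS}, $E_n$ is any minimizer of
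\begin{equation}\label{scheme}
F\mapsto P(F)+\frac1h\int_F d_{n-1}+\frac1{\sqrt h}\big||F|-1\big|.
\end{equation}
In the scheme of Julin \cite{J}, the same functional is minimized under the constraint $|F|=1$. We treat both at once. Put $E^h(t):=E_n$ for $nh\le t<(n+1)h$. A \emph{flat flow} is a family $E(t)$, continuous in $L^1$, such that $|E^{h_k}(t)\triangle E(t)|\to0$ for a.e.\ $t$ along some sequence $h_k\to0$. Flat flows exist for all times \cite{MSS,J}. We ask how regular they are and whether they solve \eqref{flow}.

\subsection{Main results and literature review}
\begin{thm}\label{main}
Let $E$ be any flat flow starting from a set which satisfies \eqref{data}. There is a bounded, relatively closed set $\Sigma\subset(0,\infty)$ of Hausdorff dimension at most $1/2$ such that, near every $t\in(0,\infty)\setminus\Sigma$, the family $E$ is a classical solution of \eqref{flow} in the sense of Definition \ref{def:cl}.
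\end{thm}

\begin{thm}\label{main2}
Every such flat flow is a distributional solution of \eqref{flow} in the sense of Definition \ref{def:weak}, and
\begin{equation}\label{energy}
P(E(t))+\int_0^t\int_{\partial^*E(\tau)}V^2\,d\Ha^1d\tau\le P(E_0)\qquad\text{for all }t>0.
\end{equation}
\end{thm}

Flat flows go back to Almgren, Taylor and Wang \cite{ATW} and Luckhaus and Sturzenhecker \cite{LS}. In \cite{LS} the limit is identified as a distributional solution under the hypothesis
\begin{equation}\label{LSH}
\int_0^TP(E^{h_k}(t))\,dt\to\int_0^TP(E(t))\,dt .
\end{equation}
The corresponding results for \eqref{flow} in \cite{MSS,J} rest on the same hypothesis. The regularity of the flat flow, and whether it solves the equation without \eqref{LSH}, are singled out as the main open issues in \cite{JN}; see also \cite{J}. The theorems above answer both questions in the plane.

The known regularity results concern the beginning and the end of the evolution. Julin and Niinikoski \cite{JN} proved that a flat flow starting from a $C^{1,1}$ set agrees with the classical solution up to its first singular time. Julin, Morini, Ponsiglione and Spadaro \cite{JMPS} proved exponential convergence of planar flat flows to a union of equal discs. Arya, Jeon and Julin \cite{AJJ} obtained smoothness for large times for flows approaching a single ball. Theorem \ref{main} also covers the times in between, and the boundedness of $\Sigma$ gives eventual regularity for any number of limiting discs. It is an analogue of the theorem of Leray and Scheffer on the singular times of the Navier--Stokes equations \cite{Le,Sch}, from which we take the final covering argument.

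For the flow without a constraint, \eqref{LSH} is known in the mean convex case \cite{DL}, and the relation between flat flows and Brakke flows is studied in \cite{DS}. Varifold solutions of \eqref{flow} were constructed from phase fields in \cite{T}. A varifold formulation admits parts of the interface which do not bound the set, and Brakke's regularity theorem \cite{B} requires multiplicity one. Our regularity criterion holds for every multiplicity.

\subsection{The strategy of the proof and its scope}
At most times the discrete boundaries have curvature bounded in $L^2$. Their limits are closed curves which may touch but cannot cross, and near a point of contact they are ordered tangent graphs. This description of self-contact is familiar in elasticity; see \cite[Section 3]{KMT}. It says nothing about the size of the contact set, which can be a Cantor set of positive length even for smooth graphs \cite[Section 3.1]{KMT}. To exclude such sets we need the evolution equation for each graph on a whole interval of time.

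The obstacle is that the scheme may change the topology of nearly touching curves at a cost which vanishes with $h$. Such changes could occur at a dense set of times, each being undone shortly afterwards. We show that they cannot be undone cheaply. If little energy is lost during a time $r^2$, then the curves at the beginning and near the end can be matched, with their multiplicities, and the loss of length is only $O(r^{3/2})$. Consequently the ratio of the energy loss to $r$ cannot pass from large to small values as $r$ grows. A change of topology makes this ratio large at $r=\sqrt h$, and therefore forces a loss of energy independent of $h$.

The argument is planar. We do not know whether the exponent $1/2$ is optimal, and we do not prove \eqref{LSH} itself; see Remark \ref{rem:LS}.

Section \ref{sec:def} contains the notions of solution. Section \ref{sec:geo} proves a comparison theorem for the length of systems of curves. Section \ref{sec:est} gives estimates for the scheme, and Section \ref{sec:reg} bounds the set of singular times. In Section \ref{sec:lim} we pass to the limit and describe the contact set.

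\section{Classical and weak solutions}\label{sec:def}
\begin{mydef}\label{def:cl}
The family $E$ is a classical solution on an open interval $I$ if there are a finite disjoint union of circles $M$ and a smooth family of immersions $\gamma(t):M\to\R^2$, $t\in I$, such that:
\begin{enumerate}
\item $\gamma(t)$ parametrizes the boundary of a representative of $E(t)$, with the set on its left;
\item $\gamma(t)$ is injective apart from finitely many double points, at each of which two arcs are tangent;
\item its normal velocity satisfies \eqref{flow}.
\end{enumerate}
\end{mydef}

The next definition is that of \cite{LS,MSS}.
\begin{mydef}\label{def:weak}
The family $E$ is a distributional solution if there is a function $\kappa$ such that:
\begin{enumerate}
\item $\int_0^T\int_{\partial^*E(t)}\kappa^2<\infty$ for all $T$, and for a.e.\ $t$ and all $X\in C_c^1(\R^2;\R^2)$,
\[
\int_{\partial^*E(t)}(\operatorname{div}X-\nu\cdot\nabla X\,\nu)=\int_{\partial^*E(t)}\kappa\,X\cdot\nu;
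\]
\item with $V:=\overline\kappa-\kappa$, for all $\varphi\in C_c^1([0,\infty)\times\R^2)$,
\begin{equation}\label{weak}
\int_0^\infty\int_{E(t)}\partial_t\varphi+\int_{E_0}\varphi(0,\cdot)=-\int_0^\infty\int_{\partial^*E(t)}V\varphi .
\end{equation}
\end{enumerate}
\end{mydef}

\begin{rem}
The first condition involves only the reduced boundary, with multiplicity one. It fails, for example, if $E(t)$ has a cusp which is continued by a double arc of the limiting interface.
\end{rem}

\section{Geometric properties of systems of curves}\label{sec:geo}
A \emph{system} $\Gamma$ is a finite union of disjoint $C^2$ Jordan curves. We write $\mu$ for the length measure on $\Gamma$, $L$ for its total mass, $\tau$ for the unit tangent, and $W:=\int\kappa^2d\mu$. Fix a smooth nonincreasing function $\psi$ with $\psi=1$ on $[0,1]$ and $\psi=0$ on $[2,\infty)$, and put
\[
\theta(r):=\sup_{x\in\R^2}\Big(1+\frac1r\int\psi\Big(\frac{|y-x|}r\Big)d\mu(y)\Big)^{1/2}.
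\]
In particular $\mu(B_r(x))\le r\theta(r)^2$.

\begin{lem}\label{lem:curves}
Every system has the following properties:
\begin{enumerate}
\item along an arc of length $\ell$ the tangent turns by at most $\sqrt{W\ell}$, and each curve has length at least $4\pi^2/W$;
\item $\theta(s)\le\theta(r)+2\sqrt{rW}$ for $0<s\le r$.
\end{enumerate}
\end{lem}
\begin{proof}
\textbf{Claim 1.} Use the Cauchy--Schwarz inequality and the fact that a closed curve has total absolute curvature at least $2\pi$.

\textbf{Claim 2.} This is the usual monotonicity formula. Let $x=0$ and $\Theta(r):=r^{-1}\int\psi(|y|/r)\,d\mu$. The first variation formula for the field $\psi(|y|/r)y$, together with $\psi'\le0$, gives
\[
-r^2\Theta'(r)=\int\Big(\psi+\frac{|y|}r\psi'\Big)d\mu\le2r\int|\kappa|\psi\,d\mu\le2r\sqrt{Wr\Theta(r)} .
\]
Thus $(\sqrt{1+\Theta})'\ge-\sqrt{W/r}$, and the claim follows by integration.
\end{proof}

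For a compactly supported Lipschitz function $\varphi$, put
\[
[\varphi]_r:=\Big(\sum_A r^2\|\nabla\varphi\|_{L^\infty(A)}^2\Big)^{1/2},
\]
where $A$ runs over the squares of the grid $r\mathbb Z^2$. The constants in the next theorem depend neither on the total length nor on the distance between different arcs.

\begin{thm}\label{thm:length}
For every $N\ge1$ there are $\delta=\delta(N)\in(0,1)$ and $C_N$ with the following property. Let $\Gamma,\tilde\Gamma$ be systems and let $r>0$. Assume that
\begin{enumerate}
\item[(a)] $\mu(B_s(x))\le Ns$ for all $x$ and all $s\le r/\delta$;
\item[(b)] $rW\le\delta$ and $r\tilde W\le\delta$;
\item[(c)] $\big|\int\varphi\,d(\mu-\tilde\mu)\big|\le\delta r\,(\|\varphi\|_\infty+[\varphi]_r)$ for all compactly supported Lipschitz $\varphi$.
\end{enumerate}
Then $L-\tilde L\le C_N\,r\sqrt{rW}$.
\end{thm}
\begin{proof}
By scaling let $r=1$. We write $o(1)$ for quantities which tend to zero with $\delta$, uniformly for fixed $N$.

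\textbf{Step 1: the local picture.} Given $p\in\Gamma$, take coordinates $(x,y)$ centred at $p$, with the $x$-axis tangent to $\Gamma$. We claim that for small $\delta$ there is a rectangle $Q=(-10,10)\times(-b,b)$, with $10\le b\le11+6N$, such that:
\begin{itemize}
\item neither system comes within distance $2$ of the horizontal sides of $Q$;
\item $\Gamma\cap Q$ and $\tilde\Gamma\cap Q$ consist of the same number $m\le N$ of graphs over $(-10,10)$, denoted $y_1<\dots<y_m$ and $\tilde y_1<\dots<\tilde y_m$;
\item $|y_i'|+|\tilde y_i'|+|\tilde y_i-y_i|=o(1)$.
\end{itemize}
It suffices to verify this along a subsequence of any sequence of configurations with $\delta\to0$. By (a) and (c), both systems have locally bounded length. By (b) and Lemma \ref{lem:curves}, a subsequence of each converges locally in $C^1$ to a union of lines with integer multiplicities. The limiting lines of $\Gamma$ are parallel, because its arcs do not cross, and by (a) their total multiplicity is at most $N$. By (c) the two limiting measures coincide, so $\tilde\Gamma$ has the same lines with the same multiplicities. It remains to choose $b$ such that $\pm b$ differ from the heights of these lines by at least $3$.

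\textbf{Step 2: matching the systems.} Let $\overline\nu(p)$ be the mean of the unit normal over the arc of length $2$ centred at $p$. Then $|\overline\nu|\le1$ and $|\overline\nu-\nu|+|\overline\nu'|=o(1)$, where the prime is the derivative in arclength. If $p$ lies on the graph $y_i$ of one of the rectangles, with $|x|\le5$, let
\[
T(p)=p+u(p)\overline\nu(p)
\]
be the point where the line $p+\R\overline\nu(p)$ meets the graph $\tilde y_i$. Then $u$ is $C^1$, and
\begin{equation}\label{u}
|u(p)|\le2|\tilde y_i(x)-y_i(x)|=o(1).
\end{equation}

The point $T(p)$ does not depend on the rectangle. To see this, surround each point of $\Gamma$ on this line by an open segment of length $1$ centred there, and take the component of their union which contains $p$. This component lies in $Q$ and meets $y_j$ if and only if it meets $\tilde y_j$. Within it, $T(p)$ has the same rank among the points of $\tilde\Gamma$ as $p$ has among the points of $\Gamma$.

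The map $T:\Gamma\to\tilde\Gamma$ is injective. Indeed, if $T(p)=T(q)$, then $q$ lies in the rectangle of $p$ and on the same graph, and $p-q=u(q)\overline\nu(q)-u(p)\overline\nu(p)$. The components orthogonal to $\overline\nu(p)$ give $(1-o(1))|p-q|\le o(1)|p-q|$, so $p=q$. Integration by parts on the closed curves now yields
\begin{equation}\label{length}
\tilde L\ge\int|T'|\,d\mu\ge\int\tau\cdot T'\,d\mu=L-\int u\,\overline\nu\cdot\tau'\,d\mu\ge L-\sqrt W\,\|u\|_{L^2(\mu)} .
\end{equation}

\textbf{Step 3: the bound $\|u\|_{L^2(\mu)}\le C_N$.} Take a maximal $1$-separated subset of $\Gamma$ and the corresponding rectangles. Their overlap is bounded by $C_N$, and their parts $\{|x|\le1\}$ cover $\Gamma$. For each rectangle and each $i$, put $z:=\tilde y_i-y_i$, and let $\eta^\pm$ be the minimum of $|z|$ on $\pm[2,3]$. Linear interpolation between the two minimum points gives
\[
\sup_{[-1,1]}|z|\le\eta^++\eta^-+C\|z''\|_{L^2(-3,3)} .
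\]
By \eqref{u}, it follows that
\[
\|u\|_{L^2(\mu)}^2\le C_N\Big(W+\tilde W+\sum\eta^2\Big),
\]
where the sum runs over all rectangles, all $i$ and both signs.

Consider one term with $\eta>0$, and suppose that $z\ge\eta$ on the corresponding interval. Let $\zeta\ge0$ be a fixed bump function on that interval with $\int\zeta=1$. Let $g:\R\to[0,1]$ be Lipschitz, with $g=1$ on $(-\infty,0]$ and $g=0$ on $[1,\infty)$. Put
\[
\varphi(x,y):=\eta^2\,\zeta(x)\,g\Big(\frac{y-y_i(x)}\eta\Big)\min\{1,(b-|y|)_+\}.
\]
The factor $g$ equals $1$ on $y_1,\dots,y_i$ and vanishes on $\tilde y_i,\dots,\tilde y_m$. Therefore
\[
\int\varphi\,d(\mu-\tilde\mu)\ge\eta^2\big(i-(i-1)(1+o(1))\big)\ge\frac{\eta^2}2,\qquad|\varphi|+|\nabla\varphi|\le C\eta .
\]
If $z\le-\eta$, reflect the $y$-axis. Inserting the sum of all these functions in (c), we obtain
\[
\sum\eta^2\le C_N\Big(1+\big(\textstyle\sum\eta^2\big)^{1/2}\Big).
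\]
Hence $\|u\|_{L^2(\mu)}\le C_N$, and \eqref{length} completes the proof.
\end{proof}

\section{Estimates for the approximate solutions}\label{sec:est}
From now on $C,c>0$ depend only on $E_0$, further dependence is shown by subscripts, and $h$ is small. Put
\[
\En_n:=P(E_n)+\frac1{\sqrt h}\big||E_n|-1\big|,\qquad e_n:=\En_{n-1}-\En_n,\qquad S_n:=E_n\triangle E_{n-1}.
\]
Comparison with $E_{n-1}$ in \eqref{scheme} gives
\begin{equation}\label{diss}
\int_{S_n}|d_{n-1}|\le he_n,\qquad\text{and hence}\qquad\En_n\le P_0 .
\end{equation}
We use the following facts from \cite[Section 3]{MSS} and \cite[Sections 2--4]{J}, valid for $n\ge1$.
\begin{itemize}
\item[(F1)] $E_n$ is a bounded open set whose boundary $\Gamma_n$ is a system. Its curvature satisfies $\kappa_n+d_{n-1}/h=\lambda_n$ for a constant $\lambda_n$. If $|E_n|\neq1$, then $|\lambda_n|=h^{-1/2}$.
\item[(F2)] $|d_{n-1}|\le C\sqrt h$ and $|\kappa_n|\le C/\sqrt h$ on $\Gamma_n$. Moreover, $P(E_n)\le P(F)+Ch^{-1/2}|F\triangle E_n|$ whenever $F\triangle E_n\subset B_{c\sqrt h}(x)$ with $x\in\Gamma_n$.
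\item[(F3)] For $nh\le T$, the sets $E_n$ lie in a disc which depends only on $T$ and $E_0$.
\end{itemize}
For the penalized scheme, the last two assertions of (F2) follow from the first one and minimality. We write $\mu_n,L_n,W_n,\theta_n$ for the quantities associated with $\Gamma_n$.

\subsection{Estimates valid for every step}
\begin{lem}\label{lem:one}
There is $c_0\in(0,1)$ such that for $n\ge1$:
\begin{enumerate}
\item $\Gamma_n$ has reach at least $\rho:=c_0\sqrt h$. Thus $E_n$ has inner and outer tangent discs of radius $\rho$, and $d_n$ is $C^2$ on $\{|d_n|<\rho\}$;
\item $\lambda_n^2+W_n\le C(1+e_n/h)$.
\end{enumerate}
\end{lem}
\begin{proof}
\textbf{Claim 1.} The reach equals either $1/\max|\kappa_n|$ or half the length of a chord which is normal to $\Gamma_n$ at both ends \cite[Theorem 3.4]{reach}. Let $s=c'\sqrt h$ with $c'$ small, and suppose that such a chord has endpoints $x\ne y$ with $|x-y|\le s/10$. The tangent turns by less than $1$ along a length $2s$, so the two arcs of length $2s$ centred at $x$ and $y$ are disjoint. They lie in a disc $B$ centred at $x$ of radius at most $1.2s$, which we choose with $\mu_n(\partial B)=0$. Applying (F2) to the better of $E_n\cup B$ and $E_n\setminus B$ gives $4s\le1.2\pi s+Cc's$. This is false for small $c'$.

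\textbf{Claim 2.} This estimate is known (see \cite[Section 4]{J}), and we include a short proof. Let $x\in\Gamma_n$ and $f=d_{n-1}(x)$. Take the normal segment of length $c|f|\le\min\{|f|,\rho\}/2$ at $x$, directed into $E_n$ if $f>0$ and out of it if $f<0$. It lies in $S_n$, and $|d_{n-1}|\ge|f|/2$ on it. By Claim 1, \eqref{diss} and (F1),
\[
\int(\lambda_n-\kappa_n)^2d\mu_n\le Ce_n/h .
\]
For a component $U$ of $E_n$ and a point $x_U\in U$, the divergence theorems on $U$ and $\partial U$ give
\begin{equation}\label{lambda}
2\lambda_n|U|=P(U)+\int_{\partial U}(\lambda_n-\kappa_n)(x-x_U)\cdot\nu .
\end{equation}
Sum over $U$, and use $|x-x_U|\le P_0$ and $|E_n|\ge1/2$. This bounds $\lambda_n$, and then $W_n$.
\end{proof}

The next lemma controls the length measure through arbitrary changes of topology. Its proof tests with a cut-off extension of the normal, as in the relative entropy method \cite{FHLS}.

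\begin{lem}\label{lem:transport}
Let $1\le a<n$, $|E_a|=1$ and $(n-a)h\le r^2$. Suppose that
\[
\En_a-\En_n+r^2(1+W_a)\le\varepsilon r\qquad\text{for some }\varepsilon\le1 .
\]
Then:
\begin{enumerate}
\item $\theta_n(r)\le\theta_a(r)+C\sqrt\varepsilon$;
\item $\big|\int\varphi\,d(\mu_a-\mu_n)\big|\le C\sqrt\varepsilon\,r\,\theta_a(r)\,(\|\varphi\|_\infty+[\varphi]_r)$ for all compactly supported Lipschitz $\varphi$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $j\ge2$ and $d=d_{j-1}$. For $x\in\Gamma_{j-1}$, let $\ell_j(x)$ be the measure of the set of $\sigma\in(-\rho/2,\rho/2)$ with $x+\sigma\nu(x)\in S_j$. The Jacobian of these normal coordinates lies between $1/2$ and $3/2$, so \eqref{diss} implies
\begin{equation}\label{swept}
\int\ell_j^2\,d\mu_{j-1}\le Che_j,\qquad|S_j\cap\{|d|\ge\rho/2\}|\le C\sqrt h\,e_j .
\end{equation}
Let $\xi:=\beta(d/\rho)\nabla d$, where $\beta\in C_c^\infty((-\frac12,\frac12);[0,1])$ equals $1$ near $0$. At $x+\sigma\nu(x)$ we have $|\operatorname{div}\xi|\le2|\kappa_{j-1}(x)|+C|\sigma|/h$. Hence
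\[
\int_{S_j}|\operatorname{div}\xi|\le C(e_j+hW_{j-1}).
\]
Since $|\xi|\le1$ and $\xi=\nu$ on $\Gamma_{j-1}$, every bounded Lipschitz $\phi\ge0$ satisfies
\[
\int\phi\,d(\mu_{j-1}-\mu_j)\le\int_{S_j}|\operatorname{div}(\phi\xi)|\le C\|\phi\|_\infty(e_j+hW_{j-1})+\int_{S_j}|\nabla\phi| .
\]
Take $\phi=\|\varphi\|_\infty\pm\varphi$ and sum over $a<j\le m$, where $m\le n$. The contribution of the constant to the left-hand side can be dropped, because $L_m\le\En_m\le\En_a=L_a$. With Lemma \ref{lem:one} we get
\begin{equation}\label{tr1}
\Big|\int\varphi\,d(\mu_a-\mu_m)\Big|\le C\varepsilon r\|\varphi\|_\infty+\sum_{j=a+1}^n\int_{S_j}|\nabla\varphi| .
\end{equation}

Let $\theta:=\max_{a\le j\le n}\theta_j(r)$. As $\rho\le r$, the $\rho$-neighbourhoods of the grid squares have bounded overlap, and each has $\mu_{j-1}$-measure at most $C\theta^2r$. By \eqref{swept} and the Cauchy--Schwarz inequality, first in the squares and then in $j$,
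\[
\sum_{j=a+1}^n\int_{S_j}|\nabla\varphi|\le\frac{C[\varphi]_r}r\sum_{j=a+1}^n\big(\theta\sqrt{rhe_j}+\sqrt h\,e_j\big)\le C\sqrt\varepsilon\,r\,\theta\,[\varphi]_r .
\]
The choice $\varphi=\psi(|\cdot-x|/r)$ in \eqref{tr1} now gives $\theta^2\le\theta_a(r)^2+C\sqrt\varepsilon\,\theta$. Thus $\theta\le\theta_a(r)+C\sqrt\varepsilon$, and both claims follow.
\end{proof}

\subsection{Steps with a small loss of energy}
We call a step $n\ge2$ \emph{tame} if $e_n\le\varepsilon_0\sqrt h$, and \emph{wild} otherwise. The constant $\varepsilon_0>0$ depends only on $E_0$ and is fixed in the following proof.

\begin{lem}\label{lem:tame}
Let the step $n$ be tame.
\begin{enumerate}
\item $|E_n|=1$, and there is $f\in C^1(\Gamma_{n-1})$ with $|f'|,|\kappa_{n-1}f|\le1/4$ such that $x\mapsto x+f(x)\nu(x)$ is an orientation preserving diffeomorphism of $\Gamma_{n-1}$ onto $\Gamma_n$.
\item Suppose also that $|E_{n-1}|=1$, $W_{n-1}\le K$ and $h\le h_0(K)$. Let $q:=\lambda_n-f/h$ be the curvature of $\Gamma_n$, regarded as a function on $\Gamma_{n-1}$. Then
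\begin{gather}
W_n+\frac h2\|q'\|_2^2\le W_{n-1}+CK^3h,\label{W}\\
\|f\|_\infty\le2h\|q\|_\infty,\qquad\|q\|_\infty^2\le C_K(1+\|q'\|_2),\label{f}\\
\Big|\lambda_nL_{n-1}-\int\kappa_n\,d\mu_n\Big|\le C_K\sqrt h .\label{mult}
\end{gather}
\end{enumerate}
\end{lem}
\begin{proof}
\textbf{Claim 1.} By Lemma \ref{lem:one}, $\lambda_n^2\le Ch^{-1/2}<1/h$, so $|E_n|=1$ by (F1).

Let $\eta>0$ be small. By \eqref{diss}, we can choose $\varepsilon_0$ so that neither $E_n\setminus E_{n-1}$ nor $E_{n-1}\setminus E_n$ contains a disc of radius $\eta\rho/2$. Then each of the two boundaries lies within distance $\eta\rho$ of the other. Otherwise one of the two tangent discs of that radius at an offending point would lie in one of these differences.

On $\Gamma_n$, the function $d_{n-1}$ is bounded by $\eta\rho$, and its second derivative in arclength by $C/\rho$. Its first derivative is therefore at most $C\sqrt\eta$, so the outer normal of $E_n$ is within $C\sqrt\eta$ of $\pm\nabla d_{n-1}$. The minus sign is impossible, since an inner tangent disc of $E_n$ and an outer tangent disc of $E_{n-1}$ would then share a disc of radius $\rho/2$.

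Consequently, each normal segment $x+(-\rho,\rho)\nu(x)$ of $\Gamma_{n-1}$ crosses $\Gamma_n$ only transversally and only outwards, hence at most once. The projection of $\Gamma_n$ to $\Gamma_{n-1}$ is thus an injective local diffeomorphism which preserves orientation. Its image is open and closed, and meets every curve of $\Gamma_{n-1}$. Its inverse defines $f$, with $|f'|\le C\sqrt\eta$ and $|\kappa_{n-1}f|\le\eta$.

\textbf{Claim 2.} All integrals and norms below are taken on $\Gamma_{n-1}$, and $\kappa=\kappa_{n-1}$. The length element of $\Gamma_n$ and the angle between the two tangents are
\[
J=\sqrt{(1+\kappa f)^2+f'^2},\qquad\vartheta=\arctan\frac{f'}{1+\kappa f},
\]
and $qJ=\kappa-\vartheta'$. Since $q'=-f'/h$ and $f'\vartheta\ge f'^2/2$,
\[
W_n=\int q^2J=\int q\kappa-\frac1h\int f'\vartheta\le\frac12W_{n-1}+\frac12\int q^2-\frac h2\|q'\|_2^2 .
\]
Using $1\le J+|\kappa f|$, we arrive at
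\begin{equation}\label{W1}
W_n+h\|q'\|_2^2\le W_{n-1}+\int q^2|\kappa f| .
\end{equation}
The two areas agree, so
\begin{equation}\label{area}
\int f\Big(1+\frac{\kappa f}2\Big)=0 .
\end{equation}
Hence $\min f\le0\le\max f$, that is, $\min q\le\lambda_n\le\max q$. This proves the first inequality in \eqref{f}.

Each curve of $\Gamma_{n-1}$ has length at least $4\pi^2/K$, and $\|q\|_2^2\le2W_n$. Therefore
\[
\|q\|_\infty^2\le C\big(KW_n+\sqrt{W_n}\,\|q'\|_2\big).
\]
The last term of \eqref{W1} is at most $Ch\|q\|_\infty^2\sqrt{KW_n}$, so Young's inequality gives
\[
W_n+\frac h2\|q'\|_2^2\le W_{n-1}+Ch\big(K^{3/2}W_n^{3/2}+KW_n^2\big).
\]
Lemma \ref{lem:one} provides the crude bound $W_n\le Ch^{-1/2}$. For $h\le h_0(K)$ the last term is thus at most $W_n/2$, so that $W_n\le2K$. This yields \eqref{W} and the rest of \eqref{f}.

Finally, by \eqref{area} and $|J-1|\le|\kappa f|+f'^2$, the left-hand side of \eqref{mult} is at most
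\[
\int|q||J-1|+\frac1{2h}\int|\kappa|f^2\le C_K\big(h\|q\|_\infty^2+h^2\|q\|_\infty\|q'\|_2^2\big).
\]
As $h\|q'\|_2^2\le C_K$ by \eqref{W}, the estimate \eqref{mult} follows from \eqref{f}.
\end{proof}

\section{The set of singular times}\label{sec:reg}
\subsection{The cost of a wild step}
\begin{lem}\label{lem:wild}
For every $N\ge1$ there are $\varepsilon_N,c_N\in(0,\frac13)$ with the following property. Let $a\ge1$ and $K\ge1$. Assume that
\[
|E_a|=1,\qquad W_a\le K,\qquad\mu_a(B_s(x))\le Ns\quad\text{for all $x$ and all }s\le1/K,
\]
and that the step $a+1$ is wild. Put $r_n:=\sqrt{(n-a)h}$. Then
\[
\En_a-\En_n>\varepsilon_Nr_n\qquad\text{whenever }0<r_n\le c_N/K .
\]
\end{lem}
\begin{proof}
We shall choose $c_N\le\varepsilon_N\le\varepsilon_0$. The inequality then holds for $n=a+1$. Suppose that $n\ge a+2$ is the first index at which it fails, and put $r:=r_n$.

Among the indices with $(n-a)/2\le b-a\le n-a$ there is one with $e_b\le2\varepsilon_Nh/r$. Since $n$ is the first failure and the energy decreases,
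\begin{equation}\label{lower}
L_a-L_b\ge\En_a-\En_b\ge\varepsilon_Nr/2 .
\end{equation}

We apply Theorem \ref{thm:length} to $\Gamma_a$ and $\Gamma_b$. Condition (a) holds if $c_N\le\delta(N)$. Next, $rW_a\le c_N$, and Lemma \ref{lem:one} gives $rW_b\le C\varepsilon_N$. Finally,
\[
\En_a-\En_b+r^2(1+W_a)\le3\varepsilon_Nr,\qquad\theta_a(r)^2\le1+2N,
\]
so Lemma \ref{lem:transport} applies. Hence (b) and (c) hold once $\varepsilon_N$ is fixed small enough in terms of $N$. The theorem gives
\[
L_a-L_b\le C_Nr\sqrt{rK}\le C_N\sqrt{c_N}\,r ,
\]
which contradicts \eqref{lower} if $c_N$ is then chosen small enough.
\end{proof}

\begin{cor}\label{cor:eps}
For every $\Lambda\ge1$ there is $\varepsilon_1=\varepsilon_1(\Lambda)>0$ such that the following holds for $0<r\le1$ and $h\le h_0(r,\Lambda)$. If $a\ge1$, $|E_a|=1$, $\theta_a(r)\le\Lambda$ and
\begin{equation}\label{small}
\En_a-\En_{a+\lfloor r^2/h\rfloor}+r^2(1+W_a)\le\varepsilon_1r,
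\end{equation}
then all steps $n$ with $0<(n-a)h\le r^2/2$ are tame and satisfy $W_n\le1/r$.
\end{cor}
\begin{proof}
We have $W_a\le\varepsilon_1/r$. As long as the steps in this range are tame, induction with \eqref{W}, for $K=2\varepsilon_1/r$, gives
\[
W_n\le(\varepsilon_1+C\varepsilon_1^3)/r\le2\varepsilon_1/r\le1/r .
\]
Suppose that $a'+1$ is the first wild step in the range. Then $|E_{a'}|=1$ and $W_{a'}\le1/r$. Lemmas \ref{lem:transport} and \ref{lem:curves} give $\theta_{a'}(s)\le\Lambda+C$ for $s\le r$. Lemma \ref{lem:wild} therefore applies at $a'$, with $N=(\Lambda+C)^2$ and $K=1/r$. For small $h$, it shows that the energy drops by at least $\varepsilon_Nc_Nr/2$ within a further time $r^2/4$. This contradicts \eqref{small} when $\varepsilon_1<\varepsilon_Nc_N/2$.
\end{proof}

\subsection{The dimension estimate}
Let $h_k$ be the sequence which defines the flat flow. By Helly's theorem we may assume that $\En_{\lfloor t/h_k\rfloor}$ converges for every $t\ge0$ to a nonincreasing function $\En(t)$. We call $t>0$ \emph{regular} if there are an open interval $I\ni t$ and a constant $K$ such that, for all large $k$, every step $n$ with $nh_k\in I$ is tame and has $W_n\le K$. The set $\Sigma$ of all other positive times is relatively closed in $(0,\infty)$.

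\begin{lem}\label{lem:sigma}
The set $\Sigma$ has the following properties:
\begin{enumerate}
\item its Hausdorff dimension is at most $1/2$;
\item it is bounded.
\end{enumerate}
\end{lem}
\begin{proof}
Put $\omega_t(r):=\En(t-r^2)-\En(t+r^2)$.

\textbf{Claim 1.} Let $0<\alpha<1$, and suppose that $\omega_t(r)<r^{1+\alpha}$ for all $r\le r_0$, where we may take $r_0$ small. We show that $t$ is regular.

Let $r_j:=2^{-j}r_0$. For each $j$ and all large $k$, there is an index $a_j$ with
\[
a_jh_k\in(t-r_j^2/4,\,t-r_j^2/8),\qquad e_{a_j}\le Cr_j^{\alpha-1}h_k .
\]
By Lemma \ref{lem:one} and (F1), $W_{a_j}\le Cr_j^{\alpha-1}$ and $|E_{a_j}|=1$. The left-hand side of \eqref{small}, with $a=a_j$ and $r=r_j$, is thus at most $Cr_j^{1+\alpha}$. Lemmas \ref{lem:curves} and \ref{lem:transport} give
\[
\theta_{a_{j+1}}(r_{j+1})\le\theta_{a_{j+1}}(r_j)+Cr_j^{\alpha/2}\le\theta_{a_j}(r_j)+Cr_j^{\alpha/2}.
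\]
The errors are summable, and $\theta_{a_0}(r_0)^2\le1+P_0/r_0$. Hence there is $\Lambda$, independent of $j$, such that $\theta_{a_j}(r_j)\le\Lambda$ for all $k\ge k(j)$. Fix $j$ with $Cr_j^\alpha\le\varepsilon_1(\Lambda)$. Corollary \ref{cor:eps} shows that $t$ is regular, with $I=(t-r_j^2/8,t+r_j^2/8)$.

Every $t\in\Sigma$ is therefore the centre of arbitrarily short intervals $(t-r^2,t+r^2)$ on which $\En$ drops by at least $(r^2)^{(1+\alpha)/2}$. The total drop is at most $P_0$, so Vitali's covering lemma gives $\Ha^{(1+\alpha)/2}(\Sigma)\le C$. Let $\alpha\to0$.

\textbf{Claim 2.} If $e_a\le h$, then $|E_a|=1$ and $W_a\le C_1$, with $C_1$ depending only on $E_0$. By Lemma \ref{lem:curves},
\[
\theta_a(r)\le\Lambda:=\sqrt{1+P_0}+2\sqrt{C_1}\qquad\text{for }r\le1 .
\]
Fix $r\le1$ with $(2+C_1)r\le\varepsilon_1(\Lambda)$. For all large $t$ we have $\omega_t(r)<r^2/20$. For such $t$ and large $k$, there is an index $a$ with $ah_k\in(t-r^2/4,t-r^2/8)$ and $e_a\le h_k$. It satisfies \eqref{small}, so $t$ is regular.
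\end{proof}

\section{The limit $h\to0$}\label{sec:lim}
\subsection{Convergence of the curves}
Fix a regular time, with $I$ and $K$ as in the definition. We shrink $I$ and pass to subsequences when needed, which does not change $E$ or $\En$.

By Lemma \ref{lem:tame}, the curves of $\Gamma_n$ can be followed from step to step throughout $I$. Their number is bounded by Lemma \ref{lem:curves}. We may assume that this number and the integer
\[
\chi:=\frac1{2\pi}\int\kappa_n\,d\mu_n
\]
depend neither on $n$ nor on $k$. Summation of \eqref{W} gives $\sum h\|q'\|_2^2\le C_K$. By \eqref{f}, the correspondence between $\Gamma_m$ and $\Gamma_n$ therefore moves each point by at most $C_K\sqrt{|n-m|h}$.

Consider the oriented closed regular curves in a fixed disc with length at most $P_0$ and $\int\kappa^2\le K$. Modulo reparametrization they form a compact set in $C^1$. The Fr\'echet distance is a continuous metric on this set, so it induces the same topology. By (F3) and the Arzel\`a--Ascoli argument, the discrete curves converge in $C^1$, uniformly on $I$, to continuous families of immersed closed curves $\gamma_j(t)$. Their total length is $\En(t)$, and the sum of their winding numbers is the characteristic function of $E(t)$. By \eqref{mult}, the multipliers converge uniformly to
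\begin{equation}\label{lamlim}
\lambda(t)=2\pi\chi/\En(t).
\end{equation}

Locally in the parameter and in time, a limiting curve and its approximations are graphs $y$ and $y^k$ over a fixed interval, bounded in $H^2$. Let $\sigma=1$ if the outer normal points upwards, and $\sigma=-1$ otherwise. Since $f=h(\lambda_n-\kappa_n)$ tends to zero uniformly and the slopes are equicontinuous,
\[
\frac{y^k(x,t)-y^k(x,t-h_k)}{h_k}=\Big(\sigma\lambda_n+\frac{y^k_{xx}}{(1+(y_x^k)^2)^{3/2}}\Big)\Big(\sqrt{1+(y_x^k)^2}+o(1)\Big),
\]
where $o(1)\to0$ uniformly. The slopes converge uniformly and the second derivatives weakly in $L^2$. Hence
\begin{equation}\label{graph}
y_t=\frac{y_{xx}}{1+y_x^2}+\sigma\lambda(t)\sqrt{1+y_x^2}\qquad\text{a.e.}
\end{equation}
Both $y_t$ and $y_{xx}$ lie in $L^\infty_tL^2_x$. Thus $y_x$ is H\"older continuous, and so are the total length and $\lambda$. Interior Schauder estimates for \eqref{graph}, iterated together with \eqref{lamlim}, show that the curves are smooth in space and time. They move with velocity $\lambda-\kappa$, and $\lambda$ is the mean of $\kappa$ over all of them. In particular,
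\begin{equation}\label{Eprime}
\En'(t)=-\sum_j\int_{\gamma_j(t)}(\lambda-\kappa)^2\qquad\text{on }I .
\end{equation}

\subsection{The contact set}
\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{lem:sigma}, it remains to identify $\partial E(t)$ for $t\in I$.

Suppose that $m$ arcs of the curves $\gamma_j(t)$ pass through a point. They are limits of disjoint arcs, so they are tangent there. In a neighbourhood in space and time they are ordered graphs $y_1\le\dots\le y_m$, because a tame step preserves the order of the discrete arcs. The corresponding signs $\sigma_i$ alternate, because the discrete arcs bound a set. By \eqref{graph}, each gap $g=y_{i+1}-y_i\ge0$ satisfies
\begin{equation}\label{gap}
g_t-Ag_{xx}-Bg_x=-\sigma_i\lambda(t)\Big(\sqrt{1+(\partial_xy_i)^2}+\sqrt{1+(\partial_xy_{i+1})^2}\Big)
\end{equation}
with smooth coefficients $A>0$ and $B$.

\textbf{Case $\chi\ne0$.} Here $\lambda\ne0$ on $I$. A zero of $g$ is an interior minimum in space and time, so $g_t=g_x=0$ and $g_{xx}\ge0$ there. Equation \eqref{gap} forces $\sigma_i\lambda>0$ and $g_{xx}>0$. Since the signs alternate, $m\le2$. Moreover, the double points at each time are isolated, and hence finite in number. The curves $\gamma_j(t)$ therefore parametrize $\partial E(t)$ as in Definition \ref{def:cl}, and $\lambda=\overline\kappa$.

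\textbf{Case $\chi=0$.} Here $\lambda\equiv0$. By the strong maximum principle for \eqref{gap}, all arcs through a point coincide near that point. The union of the curves is thus a smooth embedded one-dimensional manifold, and each $\gamma_j(t)$ covers one of its components. By uniqueness and preservation of embeddedness for curve shortening flow, these components and their multiplicities persist throughout $I$.

Across a component, the total winding number changes by $\pm\sum_i\sigma_i$. This vanishes if the multiplicity is even and equals $\pm1$ if it is odd. Hence $\partial E(t)$ is the union of the components of odd multiplicity, and it moves with $V=-\kappa$. As $|E(t)|=1$ on $I$, we have $\overline\kappa=0$, so \eqref{flow} holds in this case as well.
\end{proof}

\begin{rem}\label{rem:LS}
Along the chosen subsequence, the perimeters converge at every regular time with $\overline\kappa\ne0$. At a regular time with $\overline\kappa=0$, any lost perimeter consists of closed smooth curves with even multiplicity. We do not exclude these, but they exert no force on $\partial E(t)$.
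\end{rem}

\subsection{The equation across the singular times}
\begin{proof}[Proof of Theorem \ref{main2}]
By \eqref{swept}, $|S_j|\le C\sqrt{he_j}$ for $j\ge2$. For the first step, \eqref{diss} and \eqref{data} give
\[
|S_1|\le|\{|d_0|\le\sqrt h\}|+P_0\sqrt h\to0 .
\]
Summing over the steps, we see that $E^{h_k}(t)\to E(t)$ for every $t\ge0$, that $E(0)=E_0$, and that
\[
|E(t)\triangle E(s)|\le C\sqrt{(t-s)(\En(s)-\En(t))}\qquad\text{for }0\le s<t .
\]
By the Cauchy--Schwarz inequality, $E$ is absolutely continuous with values in $L^1$. For a test function $\varphi$, the map $t\mapsto\int_{E(t)}\varphi$ is therefore absolutely continuous. Outside the null set $\Sigma$, Theorem \ref{main} shows that its derivative is $\int_{E(t)}\partial_t\varphi+\int_{\partial^*E(t)}V\varphi$. This proves \eqref{weak}.

The function $\En$ is nonincreasing, $\En(0)=P_0$, and $P(E(t))\le\En(t)$ by lower semicontinuity. Outside $\Sigma$, \eqref{Eprime} gives $-\En'\ge\int_{\partial^*E(t)}V^2$. This proves \eqref{energy}.

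For $t\notin\Sigma$, the reduced boundary agrees up to finitely many points with a union of smooth closed curves, each traversed once. The first variation formula of Definition \ref{def:weak} follows by integration by parts. Finally, as in \eqref{lambda},
\[
2\overline\kappa=P(E(t))+\int_{\partial^*E(t)}V\,x\cdot\nu .
\]
By (F3) and \eqref{energy}, $\overline\kappa\in L^2(0,T)$ for all $T$. Hence $\kappa=\overline\kappa-V$ has the required integrability.
\end{proof}

\end{document}
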